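\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\Acc}{\mathrm{Acc}}

\begin{document}

\title[The convergence problem in MFG is undecidable]{The convergence problem in Mean Field Games is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{91A16, 91A15, 60J27, 03D35, 03D78}
\keywords{Mean field game, finite state space, Nash system, selection of equilibria, propagation of chaos, undecidability}

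\begin{abstract}
We consider games in continuous time with a finite horizon, a finite state space and quadratic control costs. The $N$-player game has a unique Markov perfect equilibrium, whereas the mean field game may have several solutions. We prove that no algorithm can tell which solution is selected as $N\to\infty$. There is a single game, with piecewise polynomial costs, and an open set of initial distributions on which the mean field game has exactly three solutions. From almost every point of this set the equilibria converge, with propagation of chaos, and finding the limit is equivalent to the halting problem. More generally, we show that the Nash system can execute any algorithm. This yields a characterization of the pairs of parameter regions on which two solutions can be selected: they are the disjoint pairs of sets that are effectively open relative to the halting problem. Whether the equilibria converge at all is undecidable even with a halting oracle.
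\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the convergence problem for finite horizon mean field games in the absence of uniqueness. Mean field games were proposed by Lasry and Lions \cite{LL} and by Huang, Malham\'e, and Caines \cite{HMC} to describe symmetric dynamic games with many players. The convergence problem asks what happens to the Nash equilibria of these games when the number $N$ of players grows. We work with finite state dynamics and Markov feedback strategies. For each $N$ the equilibrium is then unique, and it is found by solving a system of ordinary differential equations, the Nash system. Two questions therefore make sense even when the mean field game has several solutions. Do the equilibria converge? If so, which solution do they select? We prove that both questions are algorithmically undecidable.

When the master equation has a smooth solution, convergence was established by Cardaliaguet, Delarue, Lasry, and Lions \cite{CDLL}, and for finite state spaces by Bayraktar and Cohen \cite{BC} and by Cecchin and Pelino \cite{CP}. Short horizons had been treated by Gomes, Mohr, and Souza \cite{GMS}. Without uniqueness, Lacker \cite{L16,L20} showed for diffusion models that limit points are weak solutions of the mean field game. This does not say which solutions occur, and selection remains one of the main open problems of the theory; see the survey \cite{CDicm}.

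Our starting point is the work of Cecchin, Dai Pra, Fischer, and Pelino \cite{CDFP}. For a two-state model with three solutions, they prove that the feedback equilibria select the one given by the entropy solution of the master equation, which is also the minimizer of a potential. They point to these two properties as possible routes to general models. Bayraktar and Zhang \cite{BZ} obtain a similar result for a model of Hajek and Livesay \cite{HL}, who had conjectured a criterion based on stability of the best response map. Other examples are studied in \cite{DF,NST}, and Graber and M\'esz\'aros \cite{GM} show that an entropy solution need not correspond to any equilibrium. For potential games, minimizers are selected by vanishing common noise (Cecchin and Delarue \cite{CD}). They are also selected by open-loop equilibria in linear-quadratic models (Cecchin and Dianetti \cite{CDi}) and, for generic initial conditions, in submodular models (Daudin, Jackson, and Seeger \cite{DJS}). For feedback equilibria, no general criterion has been found.

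We show that, in the class of games introduced in Section 2 of \cite{CDFP}, there is no criterion that an algorithm could evaluate. The main result is a universality property of the Nash system (Theorem~\ref{universal}). Let $f_1,f_2,\dots$ be any computable sequence of $\{0,1\}$-valued functions of a parameter $p\in(0,1)^q$. We construct a game and an open set of initial distributions, on which $p$ is a ratio of linear forms and the mean field game has exactly three solutions $m^0,m^*,m^1$. Up to an exponentially small error in total variation, the $N$-player equilibrium follows $m^{f_k(p')}$, where $k\to\infty$ and $p'\to p$ as $N\to\infty$. The data are independent of time and of $N$, and they are piecewise polynomial with rational coefficients. They can also be taken of class $\mathcal C^\infty$.

In particular, there is one fixed game in which the equilibria converge from almost every initial distribution of the open set, but finding the limit amounts to solving the halting problem. In another game, convergence itself is undecidable even with a halting oracle (Theorem~\ref{undecidable}). Each instance of these problems occupies an open set of initial distributions, so the results do not come from starting on a shock. We also determine exactly which regions of parameters can be the selection regions of the two solutions (Theorem~\ref{character}). The only constraint is the one that follows from the computability of each $N$-player game.

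The proof builds on a feature of the model in \cite{CDFP}: the equilibrium dynamics do not cross the discontinuity of the limit value function. We use such discontinuities as exact tests of whether an integer combination of occupation numbers is positive. At a discontinuity a single player can change the outcome of the game. We add players who have a reason to move only in that event, and only for a given result of the tests. Their moves are the instructions of a counter machine. Backward induction then runs the machine for a number of steps proportional to $N$. The whole computation takes place off the equilibrium path: with overwhelming probability none of these players ever moves.

Several ideas come from other areas. Gamarnik \cite{Ga} embedded counter machines in walks whose steps depend on which coordinates are positive, and deduced that their fluid limits cannot be computed. There the discontinuous rates are part of the model, while here they have to be produced by the equilibrium from regular costs. Fink \cite{Fi} and Larsson and W\"astlund \cite{LW} showed that backward induction in combinatorial lattice games is computationally universal. Universality of learning dynamics in games, over an infinite horizon, is studied in \cite{AFP,Hi}. Characterizations of singular limits by computability conditions are known for noisy cellular automata \cite{MS}. The role of pivotal players in large games is discussed in \cite{FLP}, and our two-state building block is a bank run model in the spirit of \cite{CDL}.

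Section~\ref{SectGames} sets up the games. Section~\ref{SectExample} associates a game with a machine. We solve its mean field game system, study the Nash system, and prove propagation of chaos. Section~\ref{SectSelection} contains the universality, undecidability and characterization theorems. Section~\ref{Conclusions} summarizes the results and their limits.

\section{Mean field games with finite state space}\label{SectGames}

\subsection{The $N+1$-player game}

Let $\Sigma$ be a finite set, $P(\Sigma)$ the simplex of probabilities on $\Sigma$, and $\mathcal E$ a set of directed edges between distinct states. A player in state $x$ chooses a jump rate $a_y\ge0$ for each edge $(x,y)\in\mathcal E$. She pays the running cost $L(x,a)+F(x)$, where
\[
L(x,a)=\sum_{y:(x,y)\in\mathcal E}\Big(\frac{a_y^2}{2}+\lambda_{xy}a_y\Big).
\]
At time $T$ she pays $G(x,m)$, where $m$ is the empirical measure of the other players. The $\lambda_{xy}$ and $F(x)$ are constants, and $G(x,\cdot)$ is bounded and Lipschitz on $\R^\Sigma$.

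There are $N+1$ players. A configuration is described by its occupation numbers $n\in\N^\Sigma$, with $\sum_xn_x=N+1$, and we write $n^{xy}:=n-\one_x+\one_y$. The Nash system for the value $V_x(t,n)$ of a player in state $x$, defined when $n_x\ge1$, is
\begin{equation}\label{nash}
\begin{cases}
-\partial_tV_x=\mathcal L^x_tV_x+F(x)-\frac12\sum_{y:(x,y)\in\mathcal E}\alpha_{xy}^2,\\[2pt]
\alpha_{xy}(t,n)=\big(V_x(t,n)-V_y(t,n^{xy})-\lambda_{xy}\big)^+,\\[2pt]
V_x(T,n)=G\big(x,(n-\one_x)/N\big).
\end{cases}
\end{equation}
Here $\alpha_{xy}:=0$ if $n_x=0$, and
\[
\mathcal L^x_tf(n):=\sum_{(y,z)\in\mathcal E}(n_y-\one_{\{y=x\}})\,\alpha_{yz}(t,n)\,[f(n^{yz})-f(n)]
\]
describes the jumps of the other players. It is a Markov generator on $\{n_x\ge1\}$.

We use the following standard facts; see \cite{GMS} and \cite[Section 2.1]{CDFP}. System \eqref{nash} has a unique solution. The number $V_x(t,n)$ is the least expected cost of a player whose opponents use the feedback $\alpha$, and it is attained by using $\alpha$. Up to null sets of times, $\alpha$ is the only feedback profile that is a Nash equilibrium from every initial time and configuration. The interpretation as a value gives the a priori bound
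\[
|V_x|\le B:=\|G\|_\infty+T\|F\|_\infty+\tfrac T2\textstyle\sum_{(y,z)\in\mathcal E}(\lambda_{yz}^-)^2,
\]
which is what makes the locally Lipschitz system \eqref{nash} globally solvable.

\begin{rem}
If we add all the missing edges with $\lambda_{xy}=2B$, they are never used, either in \eqref{nash} or in the mean field game. Our games thus belong to the class of \cite[Section 2]{CDFP}, in which every jump is allowed.
\end{rem}

Let $\bm n_t$ be the equilibrium process of occupation numbers. Its generator $\mathcal L_t$ is obtained from $\mathcal L_t^x$ by dropping the indicator. We write $\PP_{t,n}$ and $\E_{t,n}$ when it starts from $n$ at time $t$. Inside an expectation, a function of $m$ written without argument is evaluated at $\bm n_T/N$. Constants $C$ and the words ``for large $N$'' refer to a fixed game.

\begin{lem}\label{reduction}
Suppose that at most one edge leaves $x$, and that its equilibrium rate is at most $A$, with $A=0$ if there is no such edge. Then
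\[
\big|V_x(t,n)-\E_{t,n}[G(x,\cdot)]-(T-t)F(x)\big|\le T\Big(\frac{A^2}{2}+A\operatorname{osc}G(x,\cdot)\Big)+\frac CN .
\]
\end{lem}

\begin{proof}
The function $P(t,n):=\E_{t,n}[G(x,\cdot)]+(T-t)F(x)$ solves $-\partial_tP=\mathcal L_tP+F(x)$. If $(x,y)$ is the edge, then $W:=V_x-P$ satisfies
\[
-\partial_tW=\mathcal L^x_tW-\tfrac12\alpha_{xy}^2-\alpha_{xy}\,[P(t,n^{xy})-P(t,n)],\qquad |W(T,\cdot)|\le C/N.
\]
The maximum principle for $\mathcal L^x_t$ gives the claim.
\end{proof}

\subsection{The mean field game and the selection problem}

A solution of the mean field game with initial distribution $m_0$ is a pair $(u,m)$ such that
\begin{equation}\tag{MFG}\label{mfg}
\begin{cases}
-\dot u_x=F(x)-\frac12\sum_y a_{xy}^2,&u_x(T)=G(x,m(T)),\\[2pt]
\dot m_x=\sum_y(m_ya_{yx}-m_xa_{xy}),&m(0)=m_0,
\end{cases}
\end{equation}
where $a_{xy}=(u_x-u_y-\lambda_{xy})^+$ on edges and $a_{xy}=0$ otherwise. Since $m$ determines $u$, we also call $m$ a solution.

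\begin{defn}
The game selects the solution $m$ at $m_0$ if, for every sequence of initial configurations with $n^N/(N+1)\to m_0$, the empirical flow $\bm n_t/(N+1)$ converges to $m(t)$ in probability, uniformly on $[0,T]$.
\end{defn}

By conditioning, the same convergence then holds for i.i.d.\ initial states with law $m_0$.

\section{A game that runs a machine}\label{SectExample}

A \emph{sign machine} of dimension $d\ge1$ consists of a set $\Acc\subset\{0,1\}^d$ of accepting patterns and a vector $e(\sigma)\in\{-1,0,1\}^d$ for each $\sigma\notin\Acc$. The pattern of $c\in\Z^d$ is $\sg(c):=(\one_{\{c_i>0\}})_{i=1}^d$. The machine stops if $\sg(c)\in\Acc$. Otherwise it replaces $c$ by $c+e(\sg(c))$ and continues. Let $S(c)\in\N\cup\{\infty\}$ be the number of steps it makes from $c$. We set $e_0(\sigma):=0$ for $\sigma\notin\Acc$. For $\sigma\in\Acc$ we set $e_0(\sigma):=1$ and $e_i(\sigma):=0$ for $i\ge1$.

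The game associated with the machine has the following states and edges.
\begin{itemize}
\item \emph{Depositors}: two states $b,\bar b$ and the edge $b\to\bar b$.
\item \emph{Sensors}: for $i=1,\dots,d$, four states $w_i,w_i',\bar w_i,\bar w_i'$. A sensor \emph{fires} along the edges $w_i\to\bar w_i$ and $w_i'\to\bar w_i'$. There are also three \emph{clock} edges, $w_i\to w_i'$, $w_i'\to w_i$ and $\bar w_i\to\bar w_i'$.
\item \emph{Operators}: for each $\sigma\in\{0,1\}^d$, two states $o_\sigma,\bar o_\sigma$ and the edge $o_\sigma\to\bar o_\sigma$.
\item An isolated state $\dagger$.
\end{itemize}
The players interact through the linear forms
\[
\xi_0(m):=m_{\bar b}-m_\dagger+\sum_\sigma e_0(\sigma)m_{\bar o_\sigma},\qquad
\xi_i(m):=m_{\bar w_i}+m_{\bar w_i'}+\sum_\sigma e_i(\sigma)m_{\bar o_\sigma}\quad(1\le i\le d).
\]
For a configuration $n$, put $c(n):=(\xi_1(n),\dots,\xi_d(n))\in\Z^d$ and $\nu_i(n):=n_{w_i}+n_{w_i'}$. The move of a depositor adds $1$ to $\xi_0$, and the firing of a sensor of type $i$ adds $1$ to $\xi_i$. An operator of type $\sg(c(n))$ performs one step of the machine, or adds $1$ to $\xi_0$ if the machine has stopped. Clock moves change none of the $\xi_i$ and $\nu_i$.

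Fix a $\mathcal C^1$ function $\chi$ such that
\[
\chi=0\text{ on }(-\infty,0],\quad\chi=1\text{ on }[1,\infty),\quad\chi'>0\text{ on }(0,1),\quad I:=-\int_0^1\log\chi(r)\,dr<\infty .
\]
Our default choice is $\chi(r)=3r^2-2r^3$ on $[0,1]$. A $\mathcal C^\infty$ choice is $\psi(r)/(\psi(r)+\psi(1-r))$ with $\psi(r)=e^{-1/\sqrt r}$. Set
\[
K:=100d,\quad\theta:=\frac3{100},\quad T:=\min\Big\{T_0,\frac1{300K}\Big\},\quad\kappa:=\frac1{4|\Sigma|},\quad\rho:=10^{-6}\kappa T,
\]
where $T_0>0$ is an absolute rational constant, fixed in the proof of Lemma~\ref{sensors}. Let $\delta>0$ be any rational number with
\begin{equation}\label{delta}
\delta\le\rho,\qquad12\,\delta(I+1)\le\kappa T^2,\qquad\delta<\kappa T\min\{\chi'(r):\theta\le\chi(r)\le\tfrac12\}.
\end{equation}
Define $\chi_i(m):=\chi(\xi_i(m)/\delta)$ for $0\le i\le d$, and
\[
\Pi_\sigma:=\prod_{i:\sigma_i=1}\chi_i\prod_{i:\sigma_i=0}(1-\chi_i),\qquad h_\sigma:=\chi_0-(1-\chi_0)\Pi_\sigma .
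\]
The $\Pi_\sigma$ are nonnegative and sum to $1$, and $|h_\sigma|\le1$. The terminal costs are $G(\dagger,\cdot)=0$ and
\begin{align*}
G(b,\cdot)&=\chi_0,&G(\bar b,\cdot)&=\theta,\\
G(w_i,\cdot)&=\chi_i+2/T,&G(\bar w_i,\cdot)&=2/T,\\
G(w_i',\cdot)&=\chi_i,&G(\bar w_i',\cdot)&=0,\\
G(o_\sigma,\cdot)&=-Kh_\sigma,&G(\bar o_\sigma,\cdot)&=-Kh_\sigma-\textstyle\sum_{i=0}^de_i(\sigma)\chi_i+\frac92K .
\end{align*}
Finally, $F(\bar o_\sigma)=-3K/T$ and $\lambda_{w_i'w_i}=-R$, with $R:=3/(2T)$. All other $F(x)$ and $\lambda_{xy}$ are zero. Note that
\begin{equation}\label{fee}
G(\bar o_\sigma,m)+(T-t)F(\bar o_\sigma)=G(o_\sigma,m)+K\Big(\frac32+\frac{3t}T+\varepsilon\Big),\qquad|\varepsilon|\le\frac1{100}.
\end{equation}

We consider initial distributions in the open set $\mathcal U$ of all $m$ in the interior of $P(\Sigma)$ such that
\[
m_b,\ m_{w_i},\ m_{o_\sigma}>2\kappa,\qquad-\rho<\xi_0(m)<0,\qquad\xi_i(m)>3\delta\qquad(1\le i\le d,\ \sigma\in\{0,1\}^d).
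\]

\subsection{The mean field game system}

\begin{prop}\label{three}
For every $m_0\in\mathcal U$, system \eqref{mfg} has exactly three solutions $m^0,m^*,m^1$. For them, $\chi_0(m(T))$ is respectively $0$, a number in $(\theta,\frac12)$, and $1$. No operator moves in any of them, and the sensors have the same values and rates in all three. No depositor moves in $m^0$. For $j=0,1$, the values $u^j$ and rates $a^j$ of $m^j$ do not depend on $m_0$.
\end{prop}

\begin{proof}
Consider a solution. By \eqref{fee}, $u_{\bar o_\sigma}(t)>G(o_\sigma,m(T))$ for all $t$. Hence $u_{o_\sigma}$ is constant and operators do not move. For $i\ge1$, $\xi_i(m(t))$ is then nondecreasing, so $\chi_i(m(T))=1$. This determines the values and rates of the sensors.

Let $\eta:=\chi_0(m(T))$. Solving the equation for $u_b$ gives
\[
a_{b\bar b}(t)=\frac{(\eta-\theta)^+}{1+\frac12(T-t)(\eta-\theta)^+}.
\]
A player starting in $b$ therefore moves with probability $\Phi(\eta):=1-(1+\frac T2(\eta-\theta)^+)^{-2}$. The solutions of \eqref{mfg} correspond one to one to the roots in $[0,1]$ of
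\begin{equation}\label{consistency}
\eta=\chi\big([\xi_0(m_0)+m_{0,b}\,\Phi(\eta)]/\delta\big).
\end{equation}
On $[0,\theta]$ the right-hand side vanishes, and the only root is $0$. On $(\theta,1]$ we have $m_{0,b}\Phi'\ge\kappa T=10^6\rho$. Thus the right-hand side equals $1$ on $[\frac12,1]$, where the only root is $1$. On $[\theta,\frac12]$, the function $\xi_0(m_0)+m_{0,b}\Phi(\eta)-\delta\chi^{-1}(\eta)$ goes from a negative to a positive value, and it is strictly increasing by \eqref{delta}. This gives exactly one more root.
\end{proof}

\subsection{Properties of the $N+1$-player game}

Let $\alpha_b$ and $\alpha_\sigma$ denote the equilibrium rates of the edges $b\to\bar b$ and $o_\sigma\to\bar o_\sigma$, and let $n^b$ and $n^\sigma$ be the configurations after these moves. Define
\[
s(t,n):=\E_{t,n}[\chi_0],\qquad g_\sigma(t,n):=\E_{t,n}[(1-\chi_0)\Pi_\sigma],\qquad H_\sigma:=s-g_\sigma .
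\]
Then $0\le g_\sigma\le1-s$. One may think of $s$ as the probability of a run by the depositors. The first lemma shows that an operator moves only if this raises $s$ by a fixed amount.

\begin{lem}\label{operators}
The following hold for large $N$.
\begin{itemize}
\item[(i)] $\alpha_\sigma\le K$, and $\alpha_\sigma=0$ for $t\ge T/3$.
\item[(ii)] If $n_b\ge1$, then $\alpha_b(t,n)=(s(t,n)-\theta+\varepsilon)^+$ with $|\varepsilon|\le\frac1{100}$.
\item[(iii)] If $n_{o_\sigma}\ge1$, then
\[
\alpha_\sigma(t,n)=K\Big(H_\sigma(t,n^\sigma)-H_\sigma(t,n)-\frac32-\frac{3t}T+\varepsilon\Big)^+\quad\text{with }|\varepsilon|\le\frac1{50}.
\]
\item[(iv)] If $\alpha_\sigma(t,n)>0$, then $s(t,n^\sigma)\ge s(t,n)+\frac25$.
\item[(v)] The total number $J$ of operator moves in $[t,T]$ satisfies
\[
\PP_{t,n}(J\ge1)\le\tfrac52s(t,n),\qquad\PP_{t,n}(J\ge4k)\le2^{-k}\quad(k\in\N).
\]
\end{itemize}
\end{lem}

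\begin{proof}
The zero control gives $V_{o_\sigma}\le K$, and \eqref{fee} gives $V_{\bar o_\sigma}(t,\cdot)\ge3Kt/T$. This proves (i). Likewise $V_b\le1$ and $V_{\bar b}=\theta$, so $\alpha_b\le1$. Lemma~\ref{reduction} then yields $|V_b-s|\le\frac32T+C/N$, which proves (ii).

For (iii), apply Lemma~\ref{reduction} to $o_\sigma$ with $A=K$ and to $\bar o_\sigma$ with $A=0$, and use \eqref{fee}. The error, divided by $K$, is at most $\frac52KT+\frac1{100}+C/N\le\frac1{50}$.

If $\alpha_\sigma(t,n)>0$, then (iii) gives $s(t,n^\sigma)-s(t,n)>\frac32-\frac1{50}-g_\sigma(t,n)\ge\frac25$, which is (iv).

The process $s(\cdot,\bm n_\cdot)$ is a martingale with values in $[0,1]$, and it jumps up by at least $\frac25$ at every operator move. Optional stopping at the first such move gives the first bound in (v). The expected sum of the squared jumps is at most $\frac14$, so $\E_{t,n}[J]\le\frac{25}{16}$. Hence $\PP_{t,n}(J\ge4)\le\frac12$ for all $(t,n)$, and the second bound follows from the strong Markov property.
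\end{proof}

The terminal costs change by only $O(1/N)$ when $\xi_i(n)$ goes from $0$ to $1$. The next lemma shows that the sensors turn this into a difference of order one. The clock edges keep them from firing while the operators are active.

\begin{lem}\label{sensors}
The following hold for large $N$.
\begin{itemize}
\item[(i)] The firing rates vanish for $t\le T/3$.
\item[(ii)] If $t\le T/3$ and $\nu_i(n)\ge\kappa N$ for all $i$, then
\[
\E_{t,n}\big[\Pi_{\sg(c(n))}\big]\ge\tfrac{99}{100}\,\PP_{t,n}(J=0).
\]
\end{itemize}
\end{lem}

\begin{proof}
Fix $i\ge1$ and write $\tau=T-t$. A sensor that has fired has costs that do not depend on the other players. Thus $V_{\bar w_i'}=0$ and $V_{\bar w_i}=\zeta(\tau):=2/(T+\tau)$.

\emph{Step 1: the clock.} Let $y_1,y_2$ be the values in $w_i,w_i'$ of a player who may not fire and for whom $\chi_i$ is replaced by $0$:
\[
\partial_\tau y_1=-\tfrac12[(y_1-y_2)^+]^2,\qquad\partial_\tau y_2=-\tfrac12[(R-y_1+y_2)^+]^2,\qquad y_1(0)=\tfrac2T,\quad y_2(0)=0.
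\]
Since $\zeta(T/3)=R$, we have $(y_1,y_2)=(\zeta,0)$ for $\tau\le T/3$. For $\tau>T/3$,
\[
\Delta:=y_1-y_2=\tfrac R2\big(1+e^{-R(\tau-T/3)}\big)\in(\tfrac R2,R),
\]
so $y_2<0$. Moreover $\partial_\tau\Delta>-\Delta^2/2$, while $\partial_\tau\zeta=-\zeta^2/2$. Hence $\Delta>\zeta$, and therefore $y_1<\zeta$, for $\tau>T/3$. As functions of $\tau/T$, the quantities $Ty_1$, $Ty_2$, $T\zeta$ do not depend on $T$. There is thus an absolute rational constant $T_0>0$ such that, when $T\le T_0$,
\[
y_1+1\le\zeta,\qquad y_2+1\le0\qquad\text{for }\tau\in[2T/3,T].
\]
A sensor can use the optimal rates of this auxiliary problem and never fire. Hence $V_{w_i}\le y_1+1$ and $V_{w_i'}\le y_2+1$, which proves (i).

\emph{Step 2: the case $\xi_i\le0$.} Operators do not move for $t\ge T/3$. On this time interval, consider the equations for $V_{w_i}$ and $V_{w_i'}$ at configurations with $\xi_i\le0$, and regard all other components of $V$ as given. The pair $(y_1,y_2)$ solves them with zero firing rates, because $y_1\le\zeta$ and $y_2\le0$. By uniqueness it is the solution. So if $\xi_i\le0$ at time $T/3$, then $\chi_i=0$ at time $T$.

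\emph{Step 3: amplification.} For $\tau\le T/3$, $c\in\Z$ and $\nu\ge1$, define $v$ by
\begin{equation}\label{eqv}
\partial_\tau v(c,\nu)=(\nu-1)\,v(c,\nu)\,[v(c+1,\nu-1)-v(c,\nu)]-\tfrac12v(c,\nu)^2,\qquad v|_{\tau=0}=\chi\Big(\frac c{\delta N}\Big),
\end{equation}
where the first term is absent if $\nu=1$. Then $0\le v\le1$ and $v>0$ for $c\ge1$. Also $v=(1+\tau/2)^{-1}\ge1-T$ for $c\ge\delta N$. Since $\zeta\ge R$ on this interval, substitution in \eqref{nash} and uniqueness give
\[
V_{w_i}=\zeta+v(\xi_i,\nu_i),\qquad V_{w_i'}=v(\xi_i,\nu_i).
\]
Each of the $\nu_i$ remaining sensors thus fires at rate $v(\xi_i,\nu_i)$.

Let $c\ge1$, $\nu\ge\kappa N/2$, $M:=\lceil\delta N\rceil$ and $v_l:=v(c+l,\nu-l)$. By \eqref{eqv},
\[
v_{l+1}-v_l=\frac{\partial_\tau\log v_l+v_l/2}{\nu-l-1},\qquad0\le l<M,
\]
and the denominators are at least $\kappa N/4$. Sum over $l$ and integrate. Using $\log v_l\le0$ and $-\sum_{j\ge1}\log\chi(j/(\delta N))\le\delta NI$, we find
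\[
\int_0^{T/3}(v_M-v_0)\,d\tau\le\frac4{\kappa N}\Big(\delta NI+\frac{MT}6\Big)\le\frac{4\delta(I+1)}\kappa\le\frac{T^2}3 .
\]
The average of $v(c,\nu)$ over $[0,T/3]$ is therefore at least $1-2T$.

Let $P(\tau,c,\nu)$ be the expectation of $\chi_i$ given $(\xi_i,\nu_i)=(c,\nu)$ at time $T-\tau$. It solves
\[
\partial_\tau P(c,\nu)=\nu\,v(c,\nu)\,[P(c+1,\nu-1)-P(c,\nu)].
\]
The bracket is nonnegative, because $\chi$ is nondecreasing and two copies of a pure birth chain can be coupled so as to keep their order. Hence $P$ is nondecreasing in $\tau$. It is also a supersolution of the linear equation with coefficient $(\nu-1)v$ in place of $\nu v$. By \eqref{eqv}, $v$ is a subsolution of that equation with the same initial value, so $P\ge v$. It follows that $P(T/3,c,\nu)\ge1-2T$ for $c\ge1$ and $\nu\ge\kappa N/2$.

\emph{Step 4: conclusion.} Suppose that $\xi_i(n)\ge1$ and $\nu_i(n)\ge\kappa N$. After time $T/3$, $\xi_i$ is nondecreasing and $\xi_i+\nu_i$ is constant. At time $2T/3$, either $\xi_i\ge\delta N$, and then $\chi_i=1$ at time $T$, or $\nu_i\ge\kappa N/2$, and Step 3 applies. Thus $\E_{T/3,n}[\chi_i]\ge1-2T$. Together with Step 2, this gives
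\[
\E_{T/3,n}[\Pi_{\sg(c(n))}]\ge1-2Td\ge\tfrac{99}{100}
\]
for $n$ as in (ii). The event $\{J=0\}$ is determined by time $T/3$. By (i), on this event $c$ and the $\nu_i$ do not change on $[t,T/3]$. The Markov property gives (ii).
\end{proof}

We can now show that the equilibrium decides whether the machine stops.

\begin{thm}\label{simulation}
Let $N$ be large and $n/(N+1)\in\mathcal U$.
\begin{itemize}
\item[(i)] If $S(c(n))=\infty$, then $\PP_{0,n}$-almost surely no depositor and no operator moves.
\item[(ii)] If $S(c(n))\le\rho N$, then $1-s(0,n)\le e^{6-7\rho N}$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of (i)]
Let $\mu(t,n)$ be the probability under $\PP_{t,n}$ that some depositor or operator moves. Then $s\le\mu$ on $\{\xi_0\le0\}$. Define
\[
\mathcal R_t:=\begin{cases}\{n:\xi_0(n)\le0\},&t\ge T/3,\\ \{n:\xi_0(n)\le0,\ S(c(n))=\infty,\ \nu_i(n)\ge\kappa N\text{ for all }i\},&t<T/3.\end{cases}
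\]
By Lemma~\ref{sensors}(i), the process cannot leave these sets unless a depositor or an operator moves.

We claim that if $\mu(t,\cdot)\le\frac1{100}$ on $\mathcal R_t$, then $\alpha_b(t,\cdot)$ and all the $\alpha_\sigma(t,\cdot)$ vanish on $\mathcal R_t$. For $\alpha_b$ this follows from Lemma~\ref{operators}(ii). For $\alpha_\sigma$ we may assume $t<T/3$. Let $n\in\mathcal R_t$ with $n_{o_\sigma}\ge1$. If $\sigma=\sg(c(n))$, then $\sigma\notin\Acc$ and $n^\sigma\in\mathcal R_t$. Hence $s(t,n^\sigma)\le\frac1{100}$, and $\alpha_\sigma(t,n)=0$ by Lemma~\ref{operators}(iv). If $\sigma\ne\sg(c(n))$, then Lemma~\ref{sensors}(ii) gives
\[
g_\sigma(t,n)\le1-\E_{t,n}[\Pi_{\sg(c(n))}]\le\tfrac1{50}.
\]
Thus $H_\sigma(t,n^\sigma)-H_\sigma(t,n)\le1+\frac1{50}$, and $\alpha_\sigma(t,n)=0$ by Lemma~\ref{operators}(iii). The claim is proved.

Let $t_*$ be the infimum of the times $t$ such that $\mu(t',\cdot)=0$ on $\mathcal R_{t'}$ for all $t'\in[t,T]$. The function $\mu$ is continuous in time and the finite sets $\mathcal R_t$ are nondecreasing. So $\mu(t_*,\cdot)=0$ on $\mathcal R_{t_*}$. If $t_*>0$, the hypothesis of the claim holds on some interval $[t_*-\epsilon,t_*]$. The claim then gives $\mu(t,\cdot)=0$ on $\mathcal R_t$ throughout this interval, a contradiction. Hence $\mu(0,\cdot)=0$ on $\mathcal R_0$, which contains the initial configuration.
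\end{proof}

\begin{proof}[Proof of (ii)]
With $M=\lceil\delta N\rceil$, set $D(n):=S(c(n))+(M-\xi_0(n))^+$. Let $\mathcal A$ be the set of configurations such that $D(n)<\infty$ and
\[
\nu_i(n)\ge\kappa N,\qquad n_b\ge\kappa N+D(n),\qquad n_{o_\sigma}\ge\kappa N+D(n)\qquad\text{for all }i,\sigma .
\]
Write $\varphi:=1-s$ and
\[
\Lambda(t):=\max_{n\in\mathcal A}e^{-3D(n)}\varphi(t,n).
\]
Let $t\le T/300$ be such that $\Lambda(t)>0$, and let $n$ attain the maximum. Since $\xi_0$ never decreases, $\varphi=0$ on $\{\xi_0\ge M\}$. Hence $\xi_0(n)<M$. Put $\sigma:=\sg(c(n))$. Whether or not $\sigma$ is accepting, both $n^b$ and $n^\sigma$ lie in $\mathcal A$, and $D(n^b)=D(n^\sigma)=D(n)-1$. By maximality,
\begin{equation}\label{drop}
\varphi(t,n^b)\le e^{-3}\varphi(t,n),\qquad\varphi(t,n^\sigma)\le e^{-3}\varphi(t,n)\le\tfrac1{20}.
\end{equation}

We show that one of these two moves has rate at least $\frac1{100}$. If $s(t,n)\ge\frac1{20}$, this holds for $\alpha_b$ by Lemma~\ref{operators}(ii). Suppose that $s=s(t,n)<\frac1{20}$. Lemmas~\ref{sensors}(ii) and \ref{operators}(v) give
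\[
g_\sigma(t,n)\ge\E_{t,n}[\Pi_\sigma]-s\ge0.99\,(1-2.5\,s)-s,
\]
so $H_\sigma(t,n)\le4.5\,s-0.99\le-0.76$. By \eqref{drop}, $H_\sigma(t,n^\sigma)\ge2s(t,n^\sigma)-1\ge0.9$. Lemma~\ref{operators}(iii) now yields
\[
\alpha_\sigma(t,n)\ge K(0.9+0.76-1.5-0.01-0.02)\ge K/10 .
\]

No move contributes a positive term to $\mathcal L_t\varphi(t,n)$. Indeed, sensors do not fire at time $t$. Clock moves preserve $\mathcal A$ and $D$, so they cannot increase $\varphi$ at a maximum point. Every operator with a positive rate decreases $\varphi$, by Lemma~\ref{operators}(iv), and depositors decrease it by \eqref{drop}. Since $n_b,n_{o_\sigma}\ge\kappa N$, we obtain
\[
-\partial_t\varphi(t,n)=\mathcal L_t\varphi(t,n)\le-\frac{\kappa N}{100}(1-e^{-3})\,\varphi(t,n)\le-\frac{\kappa N}{200}\,\varphi(t,n).
\]
As $\Lambda$ is a maximum of finitely many $\mathcal C^1$ functions, this gives $\dot\Lambda\ge\frac{\kappa N}{200}\Lambda$ almost everywhere on $[0,T/300]$. Since $\Lambda\le1$, we get
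\[
\Lambda(0)\le e^{-\kappa TN/60000}\le e^{-16\rho N}.
\]
The initial configuration in (ii) has $D\le3\rho N+2\le\kappa N$, so it belongs to $\mathcal A$. There $\varphi(0,\cdot)\le e^{3D}\Lambda(0)\le e^{6-7\rho N}$.
\end{proof}

\subsection{Convergence of the values and propagation of chaos}

Fix initial states of the $N+1$ players, with occupation numbers $n$. Let $\mathbf P_n$ be the joint law of their equilibrium trajectories. For $j=0,1$, let $\mathbf Q^j_n$ be the law obtained when they move independently, with the rates $a^j$ of Proposition~\ref{three}.

\begin{thm}[Propagation of chaos]\label{chaos}
There are $C,\gamma>0$ such that the following holds for large $N$ and $n/(N+1)\in\mathcal U$. Set $j=0$ if $S(c(n))=\infty$, and $j=1$ if $S(c(n))\le\rho N$. In both cases,
\begin{equation}\label{tv}
\|\mathbf P_n-\mathbf Q^j_n\|_{TV}+|V_b(0,n)-u^j_b(0)|\le Ce^{-\gamma N}.
\end{equation}
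\end{thm}

\begin{proof}
The two processes can be coupled so that they separate at a rate equal to the total difference of their jump rates. Hence
\begin{equation}\label{coupling}
\|\mathbf P_n-\mathbf Q^j_n\|_{TV}\le\sum_{(x,y)\in\mathcal E}\E_{0,n}\int_0^T(\bm n_t)_x\,|\alpha_{xy}(t,\bm n_t)-a^j_{xy}(t)|\,dt .
\end{equation}
Let $x=b$ and $i=0$, or let $x\in\{w_i,w_i'\}$ with $i\ge1$. For every configuration $n'$ with $n'_x\ge1$,
\begin{equation}\label{sandwich}
u^1_x(t)-\E_{t,n'}[1-\chi_i]\le V_x(t,n')\le u^1_x(t).
\end{equation}
Indeed, $u^1_x$ is the value of the single player problem in which $\chi_i$ is replaced by $1$. This replacement raises the terminal cost by an amount between $0$ and $1-\chi_i(\bm n_T/N)$; note that a player in an unbarred state does not contribute to $\xi_i$. The upper bound follows by using the rates $a^1$ in the game. The lower bound follows because the equilibrium rates of the player form a bounded predictable control for the single player problem.

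\emph{Sensors.} After firing, a sensor has exactly the mean field rates. Only operators can decrease $\xi_i$. So if $\xi_i(n')\ge2\delta N$, Lemma~\ref{operators}(v) gives $\E_{t,n'}[1-\chi_i]\le2^{1-\delta N/4}$. Clock moves preserve $\xi_i$, so \eqref{sandwich} shows that all rates of sensors of type $i$ at $n'$ are within $2^{1-\delta N/4}$ of their mean field values. Initially $\xi_i\ge3\delta N$, and it falls below $2\delta N$ with probability at most $2^{1-\delta N/4}$. The rates being bounded, the sensors contribute at most $CN2^{-\delta N/4}$ to \eqref{coupling}.

\emph{Depositors and operators.} If $j=0$, they contribute nothing, by Theorem~\ref{simulation}(i), and $V_b(0,n)=0=u^0_b(0)$. Let $j=1$. By \eqref{sandwich}, $|V_b-u^1_b|$ and $|\alpha_b-a^1_{b\bar b}|$ are at most $1-s$ wherever $n_b\ge1$. By Lemma~\ref{operators}(i) and (iv), $\alpha_\sigma\le\frac52K(1-s)$. The martingale property gives $\E_{0,n}[1-s(t,\bm n_t)]=1-s(0,n)$, and we conclude by Theorem~\ref{simulation}(ii).
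\end{proof}

If $n^N/(N+1)\to m_0\in\mathcal U$, then under $\mathbf Q^j_{n^N}$ the empirical flow converges to $m^j$, by the law of large numbers. By \eqref{tv}, the same is true under the equilibrium law, along any subsequence on which the theorem applies with that value of $j$.

\subsection{Potential structure}\label{SubPotential}

Let $X$ be a primitive of $\chi$, and set
\[
\mathcal G(m):=-\delta\sum_{i=0}^dX(\xi_i(m)/\delta)+\sum_xG(x,0)\,m_x .
\]
Inspection of the costs shows that
\[
G(y,m)-G(x,m)=\partial_{m_y}\mathcal G(m)-\partial_{m_x}\mathcal G(m)\qquad\text{for all }(x,y)\in\mathcal E .
\]
Thus $G(x,\cdot)-\partial_{m_x}\mathcal G$ depends only on the connected component of $x$. In \eqref{mfg}, such a term shifts $u$ by a constant on each component and changes no rate. Up to these shifts, \eqref{mfg} is the Pontryagin system for the minimization of
\[
\int_0^T\sum_xm_x(t)\,[L(x,a_x(t))+F(x)]\,dt+\mathcal G(m(T)).
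\]
In this sense all our mean field games are potential; compare the convention of \cite{CD}, which allows a term independent of the state. The terms $-Kh_\sigma$, which drive the computation in the Nash system, have no effect on the mean field flows.

\section{Selection rules and undecidability}\label{SectSelection}

A \emph{rule} in dimension $q\ge1$ is a total computable map $\N\times\Q^q\to\{0,1\}$, written $(k,p)\mapsto f_k(p)$. No bound on its running time is assumed. We use the maximum norm on $\R^q$, and set
\[
p(m):=\Big(\frac{\xi_i(m)}{\xi_{q+1}(m)}-1\Big)_{i=1}^q .
\]

\subsection{Universality of the Nash system}

A \emph{counter program} is a finite list of labeled instructions acting on finitely many counters with values in $\N$. An instruction either increments a counter and jumps to a given label, or tests a counter, decrements it if it is positive, and jumps to a label that depends on the test. Every computable function is computed by such a program, which can be obtained effectively \cite{Mi}. We allow two terminal labels, \emph{accept} and \emph{reject}.

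\begin{lem}\label{program}
From a program for a rule $f$ one can compute a sign machine of dimension $d>q+1$ and an integer $C_0$ with the following property. There is an unbounded function $k:\N\to\N$ with $k(0)=0$ and increments in $\{0,1\}$. Let $c\in\Z^d$ have positive entries, with $x:=c_{q+1}$ large and $x<c_i<2x$ for $i\le q$. Put $k=k(\lfloor\log_2x\rfloor)$. Then there is $\hat p\in\Q^q$ with $|\hat p_i-(c_i/x-1)|\le2/k$ for all $i\le q$, such that
\[
S(c)\le C_0\textstyle\sum_ic_i\quad\text{if }f_k(\hat p)=1,\qquad S(c)=\infty\quad\text{if }f_k(\hat p)=0 .
\]
\end{lem}

\begin{proof}
Fix a counter subroutine that computes $f_k(a/k)$ from $k\ge1$ and $a\in\{0,\dots,k\}^q$. Consider an endless program whose stage $k=1,2,\dots$ runs this subroutine on every such $a$. Let $k(l)$ be the number of stages that it completes within $l$ instructions. On input $(c_1,\dots,c_q,x)$, our main program proceeds as follows.
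\begin{enumerate}
\item It computes $l=\lfloor\log_2x\rfloor$ by repeatedly halving a copy of $x$.
\item It runs the endless program for $l$ instructions, and so finds $k=k(l)$. It rejects if $k=0$.
\item It computes $y=\lceil x/k\rceil$ and $a_i=\lfloor(c_i-x)/y\rfloor\in\{0,\dots,k\}$, by repeated subtraction.
\item It runs a fresh copy of the subroutine on $(k,a)$, and accepts or rejects according to the answer.
\end{enumerate}
Step (1) takes $O(x+x/2+\cdots)$ instructions and step (2) takes $O(l)$. In step (3), each division takes a time linear in its two arguments. The subroutine in step (4) takes at most $l$ instructions, because the same call was completed in step (2). The total is $O(x)$, with a constant depending only on $q$. With $\hat p:=a/k$,
\[
0\le\frac{c_i-x}x-\hat p_i\le\frac1k+\frac kx\le\frac2k
\]
for large $x$, since $k\le\log_2x$.

It remains to turn this program into a sign machine. Take one coordinate for each counter, the inputs first, one for each label, and one more, called the flag. While the flag is positive, the machine decrements the first positive coordinate among the non-input counters and the labels. If there is none, it decrements the flag. When neither the flag nor any label is positive, it increments the initial label. When the flag is not positive and exactly one label is, it executes that instruction: it updates the counter, and moves one unit from the current label to the next. Such a pattern is accepting if the label is \emph{accept}. In all other cases, including the label \emph{reject}, we set $e(\sigma)=0$.

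Each of these moves depends only on $\sg(c)$ and lies in $\{-1,0,1\}^d$. After at most $1+\sum_ic_i$ steps the machine starts the program on the correct input, with all other counters at zero. It then follows the program step by step.
\end{proof}

\begin{thm}[Universality]\label{universal}
From a program for a rule $f$ one can compute a game of the form described in Section~\ref{SectExample}, an open rational polyhedron $O\subset\mathcal U$ with $p(O)=(0,1)^q$, and a rational affine map $p\mapsto m[p]$ from $(0,1)^q$ to $O$ with $p(m[p])=p$. They have the following property.

Let $n^N/(N+1)\to m_0\in O$. There are integers $k_N\to\infty$, which take every large value and satisfy $k_N\le\log_2(N+1)$, and points $p_N\in\Q^q$ with $|p_N-p(n^N)|\le2/k_N$, such that \eqref{tv} holds for all large $N$ with
\[
j=f_{k_N}(p_N).
\]
In particular, the game selects $m^j$ at $m_0$ if, on some neighborhood of $p(m_0)$, $f_k\equiv j$ for all large $k$.
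\end{thm}

\begin{proof}
Take the game associated with the machine of Lemma~\ref{program}, where $\delta$ satisfies \eqref{delta} and $16dC_0\delta<\rho$. Let
\[
O:=\Big\{m\in\mathcal U:\ \xi_{q+1}<\xi_i<2\xi_{q+1}\text{ for }1\le i\le q,\quad C_0\sum_{i=1}^d\xi_i<\frac\rho2\Big\}.
\]
To define $m[p]$, give mass $3\kappa$ to each of $b,w_i,o_\sigma$, mass $2^{-d}\delta$ to each $\bar o_\sigma$, and mass $\delta$ to $\bar b$. Choose the mass of $\dagger$ so that $\xi_0=-\rho/2$. Choose equal masses for $\bar w_i$ and $\bar w_i'$ so that $\xi_i=4\delta(1+p_i)$ for $1\le i\le q$, and $\xi_i=4\delta$ for $i>q$. These masses are positive and sum to at most $\frac34+\frac\rho2+(9d+4)\delta<1$. Share the rest equally among the $w_i'$. Then $m[p]\in O$.

For large $N$ we have $n^N/(N+1)\in O$. Hence Lemma~\ref{program} applies to $c(n^N)$, and $C_0\sum_ic_i(n^N)\le\rho N$. Theorem~\ref{chaos} then gives \eqref{tv}, with $p_N=\hat p$ and $k_N=k(\lfloor\log_2x_N\rfloor)$, where $x_N:=\xi_{q+1}(n^N)$. Since $x_N/N$ has a positive limit, $\lfloor\log_2x_N\rfloor$ tends to infinity and takes every large value. The same is then true of $k_N$.
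\end{proof}

\subsection{Undecidability}

Fix a standard enumeration $\mathsf M_1,\mathsf M_2,\dots$ of Turing machines with empty input, each printing at most one output symbol per step. No algorithm decides from $l$ whether $\mathsf M_l$ halts. Whether $\mathsf M_l$ prints only finitely many symbols is a $\Sigma^0_2$-complete problem, so it cannot be decided even with an oracle for halting \cite{So}.

For $q=1$, let
\[
O_l:=\Big\{m\in O:\frac1{l+1}<p(m)<\frac1l\Big\},\qquad l\ge1.
\]
These open polyhedra cover $O$ up to a null set, and $O_l$ contains the explicit rational point $m[2/(2l+1)]$.

\begin{thm}[Undecidability]\label{undecidable}
Each of the following holds for some fixed game as in Theorem~\ref{universal}, with $q=1$.
\begin{itemize}
\item[(i)] For every $l$ and every $m_0\in O_l$, the game selects $m^1$ if $\mathsf M_l$ halts, and $m^0$ if it does not. Thus the equilibria converge from almost every $m_0\in O$, and finding the limit for rational $m_0\in\bigcup_lO_l$ is equivalent to the halting problem.
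\item[(ii)] For every $l$ and every $m_0\in O_l$, the game selects a solution if $\mathsf M_l$ prints finitely many symbols. Otherwise the empirical flows do not converge in law, for any sequence of initial configurations with $n^N/(N+1)\to m_0$. Thus convergence is undecidable even with a halting oracle.
\end{itemize}
\end{thm}

\begin{proof}
Set $f_k(p)=0$ for $p\notin(0,1)$. For $p\in(0,1)$ put $l=\lfloor1/p\rfloor$. To prove (i), let $f_k(p)=1$ if and only if $\mathsf M_l$ halts within $k$ steps, and apply Theorem~\ref{universal}.

To prove (ii), let $f_k(p)$ be the parity of the number of symbols printed by $\mathsf M_l$ within $k$ steps. If finitely many are printed, $f_k$ is eventually constant on $(\frac1{l+1},\frac1l)$. Otherwise $f_{k_N}(p_N)$ takes both values infinitely often, because $k_N$ takes every large value. Then $m^0$ and $m^1$ are both limits along subsequences.
\end{proof}

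\begin{rem}
In the game of (i), the values $V_b(0,\cdot)$ converge on each $O_l$. The limit is $\theta+(1-\theta)/(1+\frac T2(1-\theta))$ if $\mathsf M_l$ halts, and $0$ otherwise. The Nash system therefore has, almost everywhere on $O$, a limit that is not computable. If $\mathsf M_l$ searches for a contradiction in ZFC, then the statement ``$m^0$ is selected on $O_l$'' is equivalent to the consistency of ZFC.
\end{rem}

\subsection{Characterization of the selection regions}

Call a subset of a Euclidean space \emph{$\Sigma^0_2$-open} if it has the form
\[
\bigcup\{B_i:r_i=\infty\},
\]
where $(B_i)$ is a computable sequence of open rational boxes, possibly empty, and $r_i\in\N\cup\{\infty\}$ are such that the relation $r_i\le l$ is decidable. One may think of $r_i$ as the running time of the $i$-th of a sequence of programs. These are the sets that are effectively open relative to the halting problem. For example, $(0,\omega)$ and $(\omega,1)$ are $\Sigma^0_2$-open whenever $\omega\in(0,1)$ is the limit of a computable sequence of rationals, even if $\omega$ itself is not computable. On $P(\Sigma)$ we use affine coordinates.

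\begin{thm}\label{character}
\leavevmode
\begin{itemize}
\item[(i)] Let $E_0,E_1\subset(0,1)^q$ be disjoint $\Sigma^0_2$-open sets. There is a game as in Theorem~\ref{universal} which, for $j=0,1$, selects $m^j$ at $m_0\in O$ if and only if $p(m_0)\in E_j$.
\item[(ii)] Conversely, consider any game of Section~\ref{SectGames} with rational, piecewise polynomial data, an open rational polyhedron $O\subset P(\Sigma)$, and a rational affine function $\xi$. Suppose that for each $m_0\in O$ there are solutions $m^0,m^1$ with $\xi(m^0(T))<0<\xi(m^1(T))$. Suppose also that, whenever $n^N/(N+1)\to m_0$, every limit point of the laws of the empirical flows is the Dirac mass at $m^0$ or at $m^1$. Then, for $j=0,1$, the set of $m_0\in O$ at which $m^j$ is selected is $\Sigma^0_2$-open.
\end{itemize}
\end{thm}

The games of Theorem~\ref{universal} satisfy the assumptions of (ii), with $\xi=\xi_0$, and preimages under $p\mapsto m[p]$ preserve $\Sigma^0_2$-openness. So the pairs of parameter regions that occur are exactly the disjoint pairs of $\Sigma^0_2$-open sets.

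\begin{proof}
(i) Merge the two lists of boxes into a single list $(B_i,r_i)$, with labels $j_i\in\{0,1\}$. Insert infinitely many empty boxes with $r_i=i$. Given $k\ge1$ and $p$, put $l=\lfloor k/2\rfloor$. Call $i\le l$ \emph{admissible} if $r_i>l$ and $B_i$ contains the closed ball of radius $3/k$ around $p$. If there is a least admissible $i$, and no $i'<i$ has $r_{i'}=l$, set $f_k(p):=j_i$. In all other cases set $f_k(p):=k\bmod2$. This is a rule.

Let $p\in E_j$, say $p\in B_{i_0}$ with $r_{i_0}=\infty$ and $j_{i_0}=j$. For $p'$ near $p$ and $k$ large, $i_0$ is admissible for $(k,p')$, and $l$ exceeds every finite $r_i$ with $i\le i_0$. The least admissible $i$ then has $r_i=\infty$, and $B_i\cap B_{i_0}$ contains $p'$. As $E_0$ and $E_1$ are disjoint, $j_i=j$. Hence $f_k(p')=j$, and $m^j$ is selected.

Now let $p\notin E_0\cup E_1$. For a large integer $i_1$, let $l=r_{i'}$ be the largest finite $r_i$ with $i\le i_1$, where $i'\le i_1$. Note that $l\to\infty$ with $i_1$. Let $k\in\{2l,2l+1\}$ and $|p'-p|\le3/k$. An admissible $i\le i_1$ would have $r_i=\infty$ and $p\in B_i$, which is impossible. So every admissible index exceeds $i'$, and $f_k(p')=k\bmod2$. Given $m_0\in O$ with $p(m_0)=p$, choose $n^N$ with $|n^N/(N+1)-m_0|=O(1/N)$. Then $|p_N-p|\le3/k_N$ for large $N$. Hence $f_{k_N}(p_N)$ takes both values infinitely often, and no solution is selected.

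(ii) The probability $\PP_{0,n}\big(\xi(\bm n_T/(N+1))>0\big)$ is obtained by solving finitely many ordinary differential equations, with known bounds and Lipschitz constants. An algorithm can therefore approximate it within $\frac1{10}$. Put $j(n)=1$ if the approximation exceeds $\frac12$, and $j(n)=0$ otherwise. We claim that $m^j$ is selected at $m_0$ if and only if there are an open rational box $B\subset O$ containing $m_0$ and an integer $N_0$ such that
\begin{equation}\label{box}
j(n)=j\quad\text{whenever }N\ge N_0\text{ and }n/(N+1)\in B .
\end{equation}
If there are no such $B$ and $N_0$, some sequence of configurations converging to $m_0$ has $j(n^N)\ne j$ infinitely often, and $m^j$ is not selected. If \eqref{box} holds, the Dirac mass at $m^{1-j}$ cannot be a limit point. The laws are tight, since the rates are bounded, so $m^j$ is selected.

Finally, enumerate the pairs $(B,N_0)$ with $B\subset O$, and let $r_i$ be the time at which an exhaustive search finds a counterexample to \eqref{box} for the $i$-th pair. This gives the required representation.
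\end{proof}

\section{Conclusions}\label{Conclusions}

For finite state games with quadratic control costs and feedback strategies, we have shown the following:
\begin{enumerate}
\item the Nash system can execute any algorithm, and the answer determines the limit, although the mean field game has just three solutions (Proposition~\ref{three} and Theorem~\ref{universal});
\item in one fixed game, finding the selected solution is equivalent to the halting problem, and in another one convergence is undecidable even with a halting oracle (Theorem~\ref{undecidable});
\item the possible selection regions of two solutions are the disjoint pairs of $\Sigma^0_2$-open sets (Theorem~\ref{character});
\item all of this happens for mean field games that are potential in the sense of Subsection~\ref{SubPotential}.
\end{enumerate}

Consequently, no entropy condition, variational principle or stability test that can be checked by an algorithm describes the feedback limit in this class. A selection theorem such as that of \cite{CDFP} has to rely on further structure of the $N$-player game.

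Our construction uses many states, and its costs are special; the results are stable under changes of the initial distribution, but we do not claim stability under changes of the costs. As in \cite{CDFP}, the jump rates are allowed to vanish, and the exact sign tests of Lemma~\ref{sensors} depend on this. We do not know whether undecidability persists for rates bounded away from zero, or for non-degenerate diffusions. The argument also needs players to react to one another's moves, so it says nothing about the open-loop selection conjecture of \cite{DJS}.

\end{document}
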